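\documentclass{article}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{defi}[theorem]{Definition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[theorem]{Remark}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\cind}{c-ind}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Ch}{Ch}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\Gd}{G^{\vee}}
\newcommand{\Gb}{\overline{G}}
\newcommand{\vb}{\overline{\varphi}}
\newcommand{\Ab}{\overline{A}}
\newcommand{\fh}{\mathfrak{h}}
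\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}

\title{The Macdonald--Vogan correspondence for unramified reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We prove Vogan's conjecture on the reduction of the tame local Langlands correspondence to the residue field for every unramified reductive group. We use the finite parameters of Imai and Vogan, and Zhu's categorical form of the local correspondence. To each irreducible representation of the finite reductive group we attach a parameter, which is read off from the support of a coherent sheaf on the stack of tame parameters. We parametrize the fibers of this map by the irreducible representations of the predicted finite groups, and we show that these labels give the leading multiplicities in parahoric restriction. There is no restriction on the type, on the centre, on the Lusztig series or on the residue characteristic.
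\end{abstract}

\section*{Introduction}

This paper establishes, for all unramified groups, the relation conjectured by Vogan \cite{Vo} between the representations of a finite reductive group and the tame local Langlands correspondence.

Let $\mathbb G$ be a connected reductive group scheme over the ring of integers of a non-archimedean local field $F$ with residue field $k$. Put $G=\mathbb G(F)$ and $\Gb=\mathbb G(k)$. Representations of $\Gb$ are inflated to the hyperspecial subgroup $K$ of $G$. A tame parameter for $G$ is a pair $\varphi=(g,x)$ in the $L$-group, where $g$ records inertia and monodromy and $x$ is the image of Frobenius. Vogan proposed that the irreducible representations of $\Gb$ are parametrized by forgetting most of $x$. The resulting packets should be indexed by the representations of a finite group. These labels should then tell which members of the $L$-packet of $\varphi$ contain a given representation of $K$.

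For $GL_N$ the parametrization is due to Macdonald \cite{Ma}, and the compatibility to Silberger and Zink \cite{SZ}. Collacciani \cite{Co} proved the conjecture for $SL_N$, by restriction from $GL_N$, and raised the problem of treating other groups. Outside type $A$ the parameters have to be modified. Imai and Vogan \cite{IV} require $g$ to be special, and keep the class $\bar x$ of $x$ in an extension of Lusztig's canonical quotient. Each such $\vb=(g,\bar x)$ has a finite stabilizer $A_{\vb}$. Imai \cite{Im} recast Lusztig's classification as a bijection between $\Irr\Gb$ and the pairs $(\vb,\psi)$ with $\psi\in\Irr A_{\vb}$. His construction does not involve $G$, and he left the relation with the local correspondence, in its categorical form, as a conjecture.

We go in the opposite direction, and extract the finite correspondence from the local one. Zhu's functor \cite{Zh} attaches to $\tau\in\Irr\Gb$ a coherent sheaf $\cF_\tau$ on the stack of tame parameters, namely the image of $\cind_K^G\tau$. It also attaches a representation $\pi(\varphi,\rho)$ of $G$ to each $\varphi$ and each irreducible representation $\rho$ of its centralizer $Z(\varphi)$. We prove the following.
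\begin{enumerate}[label=R.\arabic*]
\item Among the classes of $g$ met by the support of $\cF_\tau$ there is a largest one, and it is special. The points of the support over this class are exactly the lifts of a single finite parameter $\cM(\tau)$ (Theorem \ref{leading}).
\item The map $\cM$ is surjective. Its fiber over $\vb$ is parametrized by $\Irr A_{\vb}$, canonically up to twisting by a character (Theorem \ref{fibers}).
\item Let $\varphi$ lift $\vb$, and let $\iota:Z(\varphi)\to A_{\vb}$ be the natural map. There is a character $\varepsilon_\varphi$ of $\pi_0(Z(\varphi))$ such that the representation labelled by $(\vb,\psi)$ occurs in $\pi(\varphi,\rho)$ with multiplicity
\[\dim\Hom_{Z(\varphi)}\big(\varepsilon_\varphi\otimes(\psi\circ\iota),\rho\big).\]
Every other representation of $\Gb$ occurring in $\pi(\varphi,\rho)$ is attached to a strictly larger class (Theorem \ref{compat}).
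\end{enumerate}
The character $\varepsilon_\varphi$ takes the place of the choice of base points in \cite{Co}.

The proof compares two descriptions of the twisted traces on the asymptotic category of a two-sided cell. By Lusztig \cite{Lu15,Lu17}, the simple traces correspond to representations of $\Gb$. On the dual side, the asymptotic category acts on a set of simple modules over the noncommutative Springer resolution. We show that the dual of this action consists exactly of the elements of the extended canonical quotient. The argument for this step is adapted from the work of Losev and Ostrik on finite $W$-algebras \cite{LO}. Passing to the top cohomological degree in Zhu's functor then matches the two descriptions. The use of the noncommutative resolution to compute traces of Frobenius goes back to Propp \cite{Pr}. Cells are also studied through such traces by Reeves \cite{Rv}, and parahoric restrictions of unipotent discrete series of exceptional groups were computed by Reeder \cite{Re}.

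Three points about the scope should be made. First, we use the preprint \cite{Zh} as an input, in the form of Theorem \ref{zhu}. Outside the unipotent case it rests on the monodromic version of Bezrukavnikov's equivalence, due to Dhillon, Li, Yun and Zhu. Second, our packets for $G$ are those of the categorical correspondence. We do not study the irreducibility of $\pi(\varphi,\rho)$, or compare it with other constructions. Third, we do not compare our labelling with that of \cite{Im}; from that paper we use only a count.

Section \ref{s1} defines the finite parameters, and Section \ref{s2} states the results that we quote. Section \ref{s3} describes cells on the dual side. The correspondence is constructed in Section \ref{s4}, its fibers are parametrized in Section \ref{s5}, and the compatibility is deduced in Section \ref{s6}.

\section*{Notation}
\begin{itemize}
\item The field $k$ has $q$ elements and characteristic $p$. Coefficients lie in $\Lambda=\overline{\mathbb Q}_\ell$, with $\ell\ne p$. We fix a square root of $q$, a generator of tame inertia and a pinning of $\mathbb G$. The Weyl group is $W$.
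\item The dual group over $\Lambda$ is $\Gd\supset B^\vee\supset T^\vee$, and $\Fr$ is its pinned Frobenius automorphism. A \emph{tame parameter} is a pair
\[\varphi=(g,x)\in\Gd\times\Gd\Fr,\qquad xgx^{-1}=g^q.\]
In the Jordan decomposition $g=su$, the element $s$ has finite order prime to $p$. It is the image of tame inertia, and $\log u$ is the monodromy operator. We write $\cX$ for the stack of tame parameters modulo $\Gd$.
\item Put $\mathfrak G=\Gd/\Gd$, $\mathfrak B=B^\vee/B^\vee$ and $\St=\mathfrak B\times_{\mathfrak G}\mathfrak B$. The map $g\mapsto\Fr^{-1}(g^q)$ induces endomorphisms $\sF$ of these stacks, and $\cX$ is the fixed point stack of $\sF$ on $\mathfrak G$. For a simple root $\alpha$, let $\St_\alpha$ be the closure of the locus where the two Borel subgroups have relative position $s_\alpha$.
\item The \emph{fiber} $\cF|_\varphi$ of a coherent sheaf is the underived fiber. It is a representation of $Z(\varphi)$.
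\item Let $\cC$ be a linear category with an associative product and a multiplicative autoequivalence $\sF$. An \emph{$\sF$-trace} is a linear functor $t$ on $\cC$ with natural isomorphisms $t(XX')\cong t(X'\,\sF X)$, such that moving two factors in succession is the same as moving their product. Unless a target is specified, traces take values in finite-dimensional vector spaces.
\end{itemize}

\section{Langlands parameters for the finite group}\label{s1}

Let $g=su\in\Gd$. Put $H=Z_{\Gd}(s)$ and $Z_g=Z_{\Gd}(g)$. We call $g$ \emph{special} if $u$ is special in $H^\circ$. Write $E_{u,\xi}$ for the Springer representation of the Weyl group $W_H$ of $H^\circ$ attached to $u$ and $\xi\in\Irr\pi_0(Z_{H^\circ}(u))$. For special $g$, let $N_g\subset Z_{H^\circ}(u)$ be the intersection of the kernels of those $\xi$ for which $E_{u,\xi}$ is non-zero and lies in the family of $E_{u,1}$. Then $Z_{H^\circ}(u)/N_g$ is Lusztig's canonical quotient \cite[13.1]{Lu84}. We set
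\[\Ab_g=Z_g/N_g.\]
If $(g,x)$ is a tame parameter, then $x$ normalizes $Z_g$ and $N_g$.

\begin{defi}[\cite{IV,Im}]
A \emph{finite parameter} is a pair $\vb=(g,\bar x)$, where $(g,x)$ is a tame parameter with $g$ special and $\bar x=xN_g$. We say that $(g,x)$ \emph{lifts} $\vb$. The set of $\Gd$-conjugacy classes of finite parameters is denoted by $\overline\Phi$. The stabilizer of $\bar x$ under conjugation by $\Ab_g$ is denoted by $A_{\vb}$, and $\iota:Z(\varphi)\to A_{\vb}$ is induced by the inclusion $Z(\varphi)\subset Z_g$.
\end{defi}

For $SL_N$ every $g$ is special and $N_g=Z_{H^\circ}(u)$. One then recovers the $I_F$-equivalence classes and the component groups of \cite{Co}.

Lusztig's classification \cite{Lu84,Lu88}, in the form given in \cite{Im}, yields the count
\begin{equation}\label{count}
|\Irr\Gb|=\sum_{\vb\in\overline\Phi}|\Irr A_{\vb}|.
\end{equation}
We combine it in Section \ref{s5} with the following lemma.

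\begin{lemma}\label{bog}
Assume that $\mathbb G$ is semisimple and simply connected. A twisted group algebra of $A_{\vb}$ over $\Lambda$ with $|\Irr A_{\vb}|$ simple modules has trivial cocycle class.
\end{lemma}
\begin{proof}
The number of simple modules is the number of conjugacy classes that are regular for the cocycle. So the hypothesis says that, in the corresponding central extension by $\Lambda^\times$, commuting elements have commuting lifts. This property passes to subgroups. With this property, the extension of a direct product splits as soon as it splits over each factor. Also, an extension splits if it splits over the Sylow subgroups.

The group $A_{\vb}$ is a product over the $\Fr$-orbits of simple factors of $\Gd$. Each factor embeds in a group $\Ab_{g'}$, with $g'$ in a simple adjoint group. We claim that the Sylow subgroups of $\Ab_{g'}$ have an abelian normal subgroup with cyclic quotient.
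\begin{itemize}
\item In type $A$ the group $\Ab_{g'}$ is cyclic.
\item In types $B$, $C$ and $D$, centralizers in $SO_n$ and $Sp_{2n}$ have abelian component groups. Their images have index at most $2$ in the centralizers in the adjoint group.
\item In the exceptional types $H/H^\circ$ is cyclic, and the canonical quotient for $H^\circ$ is a product of symmetric groups $S_m$ with $m\le5$. Its Sylow subgroups are abelian unless $m\geq4$ occurs. In that case $H$ is the whole group $F_4$ or $E_8$, and $\Ab_{g'}$ is $S_4$ or $S_5$, whose Sylow subgroups are cyclic or dihedral.
\end{itemize}

It remains to split the extension over a group $P$ with an abelian normal subgroup $P_0$ and cyclic quotient generated by $c$. We recall Bogomolov's argument \cite{Bo}. The preimage of $P_0$ is abelian, so it splits. Conjugation by $c$ changes a splitting by a character of $P_0$ which is trivial on the fixed points of $c$. Such a character has the form $\mu\circ(c-1)$, so there is a $c$-stable splitting. Dividing by it leaves a central extension of a cyclic group by $\Lambda^\times$, and this splits.
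\end{proof}

\section{Hecke categories and the tame local Langlands correspondence}\label{s2}

\subsection{The finite Hecke category}
Let $\mathfrak o$ be an $\sF$-stable $W$-orbit of elements of $T^\vee$ of finite order prime to $p$. Each $s\in\mathfrak o$ defines a Kummer local system on the maximal torus of $\mathbb G_{\bar k}$. Let $U$ be the unipotent radical of the Borel subgroup. For $(w,s)\in W\times\mathfrak o$ we have the standard, costandard and simple perverse sheaves $\Delta_{w,s}$, $\nabla_{w,s}$ and $\IC_{w,s}$ on $U\backslash\mathbb G_{\bar k}/U$. Let $\cH$ be the triangulated category that they generate. It has a convolution product $*$ and a Frobenius autoequivalence $\sF$. The horocycle correspondence gives an $\sF$-trace
\[\ch:\cH\to D^b(\operatorname{Rep}\Gb),\]
which takes standard objects to cohomology complexes of Deligne--Lusztig varieties.

For a two-sided cell $\bc\subset W\times\mathfrak o$, let $\cH_{\le\bc}$ be the thick ideal generated by its simple objects. We order cells by inclusion of these ideals. Let $\cC_\bc$ be the category of finite direct sums of simple objects in $\bc$. Consider the largest perverse degree in which a convolution of two such objects has a constituent in $\bc$. Taking the $\bc$-part of the perverse cohomology in this degree defines the truncated convolution $\circ$. It makes $\cC_\bc$ an indecomposable multi-fusion category \cite{Lu15,Lu17,LY}. By a \emph{corner} we mean the fusion category cut out by a simple summand of the unit.

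\begin{theorem}\label{lus}
\begin{enumerate}[label=\textup{(\alph*)}]
\item \textup{\cite{BFO,Os,Lu14}} If $\mathfrak o=\{1\}$, each corner of $\cC_\bc$ has Frobenius--Perron dimension equal to the order of the canonical quotient of the corresponding special class.
\item \textup{\cite{Lu15,Lu17}, \cite[\S12]{LY}} The set $\Irr\Gb$ is partitioned into subsets $\Irr_\bc$, indexed by the orbits $\mathfrak o$ and the $\sF$-stable cells $\bc$. For $X\in\cC_\bc$, the constituents of $H^i(\ch X)$ belong to cells $\le\bc$. There is an integer $b$, depending on $\bc$, such that no member of $\Irr_\bc$ occurs for $i>b$. Moreover, there is a bijection $\tau\mapsto t_\tau$ from $\Irr_\bc$ to the simple $\sF$-traces on $\cC_\bc$, with
\[\dim\Hom_{\Gb}(\tau,H^b(\ch X))=\dim t_\tau(X)\qquad(X\in\cC_\bc).\]
\end{enumerate}
\end{theorem}

Part (b) is a numerical consequence of Lusztig's equivalence between the representations in $\bc$ and the twisted centre of $\cC_\bc$. Since $\cC_\bc$ is pivotal, the twisted centre is the category of $\sF$-traces.

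\subsection{The categorical correspondence}
Coherent complexes on $\St$ are composed as kernels. Let $\gamma:\mathfrak B\times_{\mathfrak G}\cX\to\St$ be the base change of the graph of $\sF$ on $\mathfrak B$, and let $\mathrm{pr}$ be the projection to $\cX$. The functor $\Ch=\mathrm{pr}_*\gamma^*$ is an $\sF$-trace. The dualizing complex of $\mathfrak B$ is trivial, so one may equally use $\gamma^!$.

\begin{theorem}[Zhu \cite{Zh}]\label{zhu}
There is a fully faithful continuous functor $\mathbb L$ from the derived category of depth-zero smooth representations of $G$ to $\operatorname{IndCoh}(\cX)$. For each $\mathfrak o$ there is a fully faithful functor $\mathbb B:\cH\to D^b\operatorname{Coh}(\St)$, compatible with convolution and with $\sF$. They have the following properties, where \textup{(b)} and \textup{(c)} hold up to fixed shifts.
\begin{enumerate}[label=\textup{(\alph*)}]
\item For $\tau\in\Irr\Gb$, the object $\cF_\tau=\mathbb L(\cind_K^G\tau)$ is a coherent sheaf in degree $0$.
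\item There is an isomorphism of $\sF$-traces $\mathbb L\circ\cind_K^G\circ\ch\cong\Ch\circ\,\mathbb B$.
\item The object $\mathbb B(\Delta_{1,s})$ is the structure sheaf of $\mathfrak B\times_{T^\vee}\{s\}$, embedded diagonally. Convolution with the free monodromic costandard and standard objects of $s_\alpha$ corresponds to convolution with $\mathcal O_{\St_\alpha}$ and with its inverse.
\end{enumerate}
\end{theorem}

Here $\mathbb L$ and $\mathbb B$ are the restrictions of Zhu's equivalences to the trivial isocrystal and to the finite Hecke category.

\subsection{The noncommutative Springer resolution}
Let $H^\circ$ be a connected reductive group over $\Lambda$, with Lie algebra $\fh$ and Grothendieck resolution $\tilde\fh\to\fh$. Bezrukavnikov's equivalence \cite{Be} gives a fully faithful functor $\mathbb B_H$ from the unipotent Hecke category of the split group dual to $H^\circ$ to $D^b\operatorname{Coh}^{H^\circ}(\tilde\fh\times_\fh\tilde\fh)$. It satisfies the analogue of Theorem \ref{zhu}(c).

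Bezrukavnikov and Mirkovi\'c \cite{BM} construct a tilting bundle on $\tilde\fh$ whose endomorphism algebra $R_H$ is locally free of finite rank over $\mathcal O_\fh$. Kernels become complexes of $R_H$-bimodules, and convolution becomes $\otimes^L_{R_H}$. We take the bundle to be pulled back from the derived algebra, and equivariant for its automorphism group and for dilations. This can be arranged without changing the $t$-structure: tensor the summands with representations that cancel their central characters, and add the twists by diagram automorphisms. Write $R_{H,e}$ for the fiber at $e\in\fh$.

\begin{theorem}\label{bez}
\begin{enumerate}[label=\textup{(\alph*)}]
\item \textup{\cite[\S11]{Be}, \cite{BL,Lu89}} There is an order-preserving bijection $\bc\mapsto C_\bc$ from two-sided cells of $W_H$ to special nilpotent classes. For $X\in\cC_\bc$, the complex $\mathbb B_HX$ is supported on $\overline{C}_\bc$. Away from the boundary it is concentrated in one degree, depending only on $\dim C_\bc$. There it is the sheaf on $C_\bc$ given by a semisimple $Z_{H^\circ}(e)$-equivariant $R_{H,e}$-bimodule $S_X$, where $e\in C_\bc$. The functor $X\mapsto S_X$ takes $\circ$ to the tensor product. It takes the unit to a non-zero direct factor of $R_{H,e}/\mathrm{rad}$.
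\item \textup{\cite{BM,BMR,BR}} For nilpotent $e$, the space $K_0(R_{H,e}\text{-}\mathrm{mod})\otimes\Lambda$ is the total homology of the Springer fiber of $e$, equivariantly for $Z_{H^\circ}(e)$. The kernels of simple reflections induce the Springer action of $W_H$, up to the sign character. The class of $\IC_w$ in $\mathbb Z[W_H]$ acts by the functor with kernel $\mathbb B_H\IC_w$, viewed as a kernel from the Springer resolution to $\tilde\fh$. In particular, let $w\in\bc$. The image of this class is zero if $e\notin\overline C_\bc$. If $e\in C_\bc$, the image lies in the span of the simple left modules occurring in $S_{\IC_w}$.
\end{enumerate}
\end{theorem}

In the references, (a) is proved for the affine Weyl group, where the cell gives all semisimple equivariant bimodules. The statement above is its restriction to $W_H$. Truncated convolution is compatible with this restriction, because the $a$-function is.

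\section{Cells on the dual side}\label{s3}

\subsection{Reduction to the centralizer of inertia}

\begin{prop}\label{endo}
The cells $\bc\subset W\times\mathfrak o$ correspond to the special classes $C_\bc\subset\Gd$ with semisimple part in $\mathfrak o$, compatibly with the orders and with $\sF$. On the completion of $\mathfrak G$ along the classes with semisimple part in $\mathfrak o$, there is an $\sF$-equivariant locally free algebra $R$, derived equivalent to $\mathfrak B$ over $\mathfrak G$. The assertions of Theorem \ref{bez}(a) hold for $\mathbb B$ and $R$, with $Z_g$-equivariant bimodules $S_X$ over the fiber $R_g$ at $g\in C_\bc$. Each corner of $\cC_\bc$ has dimension $|\Ab_g|$.
\end{prop}
\begin{proof}
Fix $s\in\mathfrak o$, and put $H=Z_{\Gd}(s)$ and $\Omega=H/H^\circ$. The map $e\mapsto s\exp(e)$ identifies the completion of $\fh/H$ along the nilpotent cone with the completion of $\mathfrak G$ in the statement.

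Let $\mathcal P$ be the set of connected components of the variety of Borel subgroups containing $s$. Intersection with $H^\circ$ identifies each component with the flag variety of $H^\circ$. Hence $\mathfrak B$ pulls back to a disjoint union of copies of $\tilde\fh$ indexed by $\mathcal P$. Likewise $\St$ pulls back to copies of $\tilde\fh\times_\fh\tilde\fh$ indexed by $\mathcal P\times\mathcal P$. The group $\Omega$ acts freely on $\mathcal P$. An $H$-equivariant complex on an $\Omega$-orbit of copies is therefore the same as an $H^\circ$-equivariant complex on one copy.

Let $\alpha$ be a simple root and let $P\in\mathcal P$. Consider the simple root of type $\alpha$ of a Borel subgroup in $P$, relative to a maximal torus containing $s$. If it is not a root of $H^\circ$, then $\St_\alpha$ joins $P$ to another copy by the diagonal of $\tilde\fh$. Otherwise it is a simple root $\beta$ of $H^\circ$, and $\St_\alpha$ joins $P$ to itself by the variety $\St_\beta$ of $H^\circ$.

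Follow a reduced word for $w$ through $\mathcal P$, and delete the letters of the first kind. What remains is a reduced word for an element $w^\circ\in W_H$. For each $\Omega$-orbit in $\mathcal P\times\mathcal P$, with a chosen representative, this gives a bijection between $W_H$ and the pairs $(w,s')$ belonging to that orbit \cite[\S4]{LY}. By Theorem \ref{zhu}(c), the objects $\mathbb B\Delta_{w,s'}$ and $\mathbb B\nabla_{w,s'}$ are $\mathbb B_H\Delta_{w^\circ}$ and $\mathbb B_H\nabla_{w^\circ}$, placed on this orbit. Both functors are fully faithful, and the perverse $t$-structure is determined by the standard objects. It follows that
\begin{equation}\label{placed}
\mathbb B\,\IC_{w,s'}\ \text{ is }\ \mathbb B_H\IC_{w^\circ},\ \text{ placed on the corresponding orbit of copies.}
\end{equation}
Thus the cells of $W\times\mathfrak o$ are the $\Omega$-orbits of cells of $W_H$. These correspond to $\Omega$-orbits of special classes of $H^\circ$, that is, to special classes of $\Gd$ with semisimple part $s$.

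Put $R=\bigoplus_{P\in\mathcal P}R_H$. In our coordinates $\sF$ is a Lie algebra automorphism composed with dilation by $q$, together with a permutation of $\mathcal P$. So $R$ is equivariant for $H$ and for $\sF$. Theorem \ref{bez}(a) now applies to each copy, by \eqref{placed}.

Finally, consider a corner attached to the copy $P$. Its simple objects lie on the orbits of the pairs $(P,\omega P)$, so the corner is graded by $\Omega$. The component of degree $\omega$ is non-zero exactly when $\omega$ stabilizes the $H^\circ$-class of $u$. This stabilizer is $Z_g/Z_{H^\circ}(u)$. The neutral component is a corner for $H^\circ$, of dimension $|Z_{H^\circ}(u)/N_g|$ by Theorem \ref{lus}(a). All non-zero components of a graded fusion category have the same dimension \cite[3.5.2]{EGNO}, so the total is $|\Ab_g|$.
\end{proof}

\subsection{The action of the canonical quotient}
Fix $\bc$ and $g=su\in C_\bc$, and write $\cC=\cC_\bc$. The unit of $\cC$ defines a direct factor $\overline R$ of $R_g/\mathrm{rad}$. Let $\cV$ be the category of finite-dimensional $\overline R$-modules, with simple objects $L_y$, $y\in Y$. Through the bimodules $S_X$, it is a module category over $\cC$. The group $Z_g$ acts on $\overline R$, hence on $Y$.

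\begin{prop}\label{kernel}
The module category $\cV$ is indecomposable. The kernel of the action of $Z_g$ on $Y$ is $N_g$.
\end{prop}
\begin{proof}
By \eqref{placed}, the set $Y$ is a disjoint union, indexed by $\mathcal P$, of copies of the corresponding set $Y^\circ$ for $H^\circ$ and $e=\log u$. Any two copies are connected by objects of $\cC$. The stabilizer in $Z_g$ of a copy is $Z_{H^\circ}(u)$. So it suffices to prove both statements for $H^\circ$, and we let $\bc$ denote the cell of $W_H$ attached to $e$.

Put $V=K_0(R_{H,e}\text{-}\mathrm{mod})\otimes\Lambda$. The classes of the $\IC_w$ in cells $\le\bc$ span a two-sided ideal of $\Lambda[W_H]$. Its quotient by the lower cells is a sum of matrix algebras, indexed by one family of representations. Let $V_\bc\subset V$ be the sum of the constituents in this family. We claim that
\begin{equation}\label{span}
\Lambda[Y^\circ]=V_\bc.
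\end{equation}

The ideal contains the central idempotents of the family. By Theorem \ref{bez}(b), it maps $V$ into $\Lambda[Y^\circ]$. This gives $V_\bc\subset\Lambda[Y^\circ]$.

Conversely, let $X\in\cH_{\le\bc}$. Away from the boundary of $C_\bc$, the cohomology sheaves of $\mathbb B_HX$ have finite filtrations by bimodules on $C_\bc$. Taking the alternating sum of their fibers gives a class in the Grothendieck group of $R_{H,e}$-bimodules. This class is additive in $X$ and vanishes on lower cells. It is also equivariant for the left action of $W_H$. Simple bimodules have the form $L\otimes L'^*$, so for $y\in Y^\circ$ we may take the coefficient of $L_y^*$. We obtain a $W_H$-equivariant map
\[f_y:K_0(\cH_{\le\bc})/K_0(\cH_{<\bc})\to V,\qquad f_y[X]=\pm[S_X\otimes L_y]\quad(X\in\cC).\]
Its image lies in $V_\bc$. Taking for $X$ the unit shows that $[L_y]\in V_\bc$. This proves \eqref{span}.

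By \cite{BoM}, a constituent of the homology of the Springer fiber below the top degree is a Springer representation of a strictly larger class. It therefore occurs in the homology for some $e'\notin\overline C_\bc$. There the ideal acts by zero, so this constituent is not in our family. Hence $V_\bc$ lies in the top homology. Up to the sign twist, which permutes the families, we get
\[\Lambda[Y^\circ]=\bigoplus_{\xi}E_{u,\xi}\otimes\xi,\]
where $\xi$ runs over the representations for which $E_{u,\xi}$ lies in the family. The vector $v=\sum_{y\in Y^\circ}[L_y]$ is invariant under $Z_{H^\circ}(u)$, so $\xi=1$ occurs. The kernel of the action is thus $N_g$, by definition.

Suppose that the module category decomposes according to $Y^\circ=Y_1\sqcup Y_2$. Then $\Lambda[Y_i]$ is spanned by the images of the $f_y$ with $y\in Y_i$, so it is $W_H$-stable. The $E_{u,\xi}$ are irreducible and pairwise distinct. Therefore the projection onto $\Lambda[Y_1]$, which commutes with $W_H$, is a linear combination of elements of $Z_{H^\circ}(u)$. It must take $v$ to a multiple of $v$. So $Y_1$ or $Y_2$ is empty.
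\end{proof}

For $z\in Z_g$, let $T_z:\cV\to\cV$ be transport of structure. Since the $S_X$ are equivariant, $T_z$ is a $\cC$-module functor. Thus it is an object of the dual category $\cD=\End_\cC(\cV)$.

\begin{cor}\label{pointed}
The isomorphism class of $T_z$ in $\cD$ depends only on the image of $z$ in $\Ab_g$. This gives a bijection from $\Ab_g$ to the simple objects of $\cD$.
\end{cor}
\begin{proof}
As $\cV$ is indecomposable, $\cD$ is a fusion category which is Morita equivalent to a corner of $\cC$. Its dimension is therefore $|\Ab_g|$, by Proposition \ref{endo} and \cite[7.16.7]{EGNO}. Representatives of $\Ab_g$ give $|\Ab_g|$ invertible objects. They act differently on $Y$, so they are pairwise non-isomorphic, and there are no other simple objects. A simple object of $\cD$ is thus determined by its action on $Y$, and the first assertion follows.
\end{proof}

\section{The Macdonald--Vogan correspondence}\label{s4}

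From now on $\bc$ is $\sF$-stable. Equivalently, there is a tame parameter $(g,x)$ with $g\in C_\bc$.

\subsection{Traces on the asymptotic category}
Such an $x$ identifies $g$ with $\sF(g)$ in $\mathfrak G$, so it induces an automorphism of $\overline R$ and a functor $T_x$ on $\cV$. The compatibility of $\mathbb B$ with $\sF$ gives isomorphisms $T_xS_X\cong S_{\sF X}T_x$. We call an endofunctor with such a multiplicative family of isomorphisms \emph{semilinear}. The semilinear functors form the category $\cD_1=\cD\,T_x$. We have $T_zT_x=T_{zx}$. By Corollary \ref{pointed}, the simple objects of $\cD_1$ are indexed by the cosets $\bar x$ with $(g,\bar x)$ a finite parameter.

For an endofunctor $Q$ of $\cV$, put $\Tr Q=\bigoplus_y\Hom(L_y,QL_y)$. Cyclicity of $\Tr$ and semilinearity of $T_x$ make
\[t_x(X)=\Tr(S_XT_x)\]
an $\sF$-trace on $\cC$. Choose a functor $T_a$ for each $a\in\Ab_g$, and put
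\[\mathfrak E_x=\bigoplus_{a\in A_{\vb}}\Hom_{\cD_1}(T_aT_x,T_xT_a),\qquad \vb=(g,\bar x).\]
Each summand is a line, and $\mathfrak E_x$ is a twisted group algebra of $A_{\vb}$. It acts on $t_x$ through conjugation by the $T_a$. Any isomorphism $T_x\cong T_{x'}$ in $\cD_1$ induces the same identification $\mathfrak E_x=\mathfrak E_{x'}$, so we also write $\mathfrak E_{\vb}$.

\begin{lemma}\label{traces}
The category of $\sF$-traces on $\cC$ is semisimple. Its simple objects $t_{\vb,\psi}$ are indexed by the pairs consisting of $\vb\in\overline\Phi$ over $C_\bc$ and $\psi\in\Irr\mathfrak E_{\vb}$. Moreover
\[t_x\cong\bigoplus_{\psi\in\Irr\mathfrak E_{\vb}}t_{\vb,\psi}\otimes\psi\]
as traces with an action of $\mathfrak E_{\vb}$.
\end{lemma}
\begin{proof}
Conjugation by the $T_a$ is an action of $\Ab_g$ on the category $\End(\cV)$, because the scalars in the associativity constraint cancel. By the double centralizer theorem \cite[7.12.11]{EGNO} and Corollary \ref{pointed}, the category $\cC$ is the category of equivariant objects in $\End(\cV)$. Let
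\[I:\End(\cV)\to\cC,\qquad I(Q')=\bigoplus_aT_aQ'T_a^{-1},\]
be the induction functor. It is a functor of $\cC$-bimodule categories.

Composition with $I$ identifies linear functors on $\cC$ with equivariant linear functors on $\End(\cV)$. The latter have the form $Q'\mapsto\Tr(Q'Q)$ for a unique equivariant object $Q$. A trace structure amounts to a multiplicative family of equivariant natural isomorphisms
\[\Tr(S_XQ'Q)\cong\Tr(Q'S_{\sF X}Q).\]
The left side is $\Tr(Q'QS_X)$, so this is a semilinear structure on $Q$, compatible with the equivariance. Hence $\sF$-traces are the same as $\Ab_g$-equivariant objects of $\cD_1$.

Under this equivalence $t_x$ corresponds to $\bigoplus_aT_a^{-1}T_xT_a$. This is the object induced from the simple object $T_x$, and its endomorphism algebra is $\mathfrak E_x$. The group $\Ab_g$ permutes the simple objects of $\cD_1$ by conjugating the cosets $\bar x$. The statement now follows from Clifford theory.
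\end{proof}

Let $\varphi=(g,x)$. An element $z\in Z(\varphi)$ gives an isomorphism $T_zT_x=T_xT_z$. We obtain a homomorphism
\begin{equation}\label{jmap}
j_\varphi:Z(\varphi)\to\mathfrak E_{\vb}^\times,\qquad\text{with $j_\varphi(z)$ homogeneous of degree }\iota(z).
\end{equation}

\subsection{The leading term of $\cF_\tau$}
Let $\cX'\subset\cX$ be the complement of the locus where $g$ lies in the boundary $\overline C_\bc\setminus C_\bc$. Let $d$ be the degree in which the objects $\mathbb BX$, $X\in\cC$, are concentrated away from this boundary.

\begin{lemma}\label{top}
For $X\in\cC$, the complex $\Ch(\mathbb BX)|_{\cX'}$ lies in degrees $\le d$. For $\varphi=(g,x)$ with $g\in C_\bc$, there is an isomorphism of $\sF$-traces on $\cC$
\[H^d(\Ch\mathbb BX)|_\varphi\cong t_x(X),\]
under which $Z(\varphi)$ acts through $j_\varphi$.
\end{lemma}
\begin{proof}
A kernel $\mathcal K$, composed with Frobenius, defines an $\mathcal O_\cX$-linear endofunctor of the derived category of $\mathfrak B\times_{\mathfrak G}\cX$. The complex $\Ch\mathcal K$ is its trace over $\cX$, and the cyclic isomorphisms of $\Ch$ are those of traces. Let $R_\cX$ be the pull-back of $R$. By Morita invariance,
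\[\Ch\mathcal K\cong R_\cX\otimes^L_{R_\cX\otimes R_\cX^{\mathrm{op}}}\mathcal K_\cX,\]
where $\mathcal K_\cX$ is the derived pull-back of the bimodule $\mathcal K$, with one action twisted by Frobenius. The cyclic isomorphisms become the rotation of tensor factors.

The algebra $R_\cX$ is locally free, and all the operations involved are right exact. Suppose that, away from the boundary, $\mathcal K$ lies in degrees $\le d$ and that $H^d\mathcal K$ has fiber $S$ at $g$. Then $\Ch\mathcal K$ lies in degrees $\le d$ on $\cX'$. The fiber of its top cohomology at $\varphi$ is the zeroth Hochschild homology of $R_g$ with coefficients in $S$ twisted by $x$. For $S=S_X$, which is semisimple, this is $t_x(X)$.

Apply the same remark to $\mathbb B(X*X')$, suitably shifted. Its top cohomology has fiber $S_X\otimes S_{X'}=S_{X\circ X'}$. So the cyclic isomorphisms of $\Ch$ induce a trace structure for $\circ$, which is that of $t_x$. Finally, $z\in Z(\varphi)$ acts through its action on $R_g$ and $S_X$. This is conjugation by $T_z$, that is, the action of $j_\varphi(z)$.
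\end{proof}

\begin{theorem}\label{leading}
There is a bijection $\tau\mapsto(\vb,\psi)$ from $\Irr_\bc$ to the set of pairs with $\vb\in\overline\Phi$ over $C_\bc$ and $\psi\in\Irr\mathfrak E_{\vb}$. It has the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The sheaf $\cF_\tau$ is supported over $\overline C_\bc$.
\item Let $\varphi=(g,x)$ with $g\in C_\bc$. Then $\cF_\tau|_\varphi\cong\psi\circ j_\varphi$ if $\varphi$ lifts $\vb$, and $\cF_\tau|_\varphi=0$ otherwise.
\end{enumerate}
\end{theorem}
\begin{proof}
Normalize the shift in $\ch$ so that Theorem \ref{zhu}(b) holds exactly. The category $\operatorname{Rep}\Gb$ is semisimple, so Theorem \ref{zhu}(a) gives natural isomorphisms
\begin{equation}\label{decomp}
H^i(\Ch\mathbb BX)\cong\bigoplus_{\tau\in\Irr\Gb}\Hom_{\Gb}(\tau,H^i(\ch X))\otimes\cF_\tau .
\end{equation}
Every $\tau\in\Irr_\bc$ occurs on the right for some $X\in\cC$, so (i) follows from Proposition \ref{endo}. Applied to the lower cells, (i) shows that only $\tau\in\Irr_\bc$ contribute to \eqref{decomp} on $\cX'$, for $X\in\cC$.

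We compare the top degrees in \eqref{decomp} on $\cX'$, as $X$ runs over $\cC$. On the left the top degree is $d$, by Lemma \ref{top} and because $t_x\neq0$. In particular, some $\cF_\tau$ with $\tau\in\Irr_\bc$ is non-zero on $\cX'$. By Theorem \ref{lus}(b), this $\tau$ occurs in degree $b$, and no member of $\Irr_\bc$ occurs above it. So $b=d$.

For $\tau\in\Irr_\bc$, put $m_\tau(X)=\Hom(\tau,H^b(\ch X))$. The same formula defines a functor on $\cH_{\le\bc}$. Consider objects whose perverse cohomology in positive degrees lies in lower cells. On these, the functor depends only on the $\bc$-part of ${}^pH^0$, by Theorem \ref{lus}(b). Hence the cyclic isomorphisms of $\ch$ make $m_\tau$ an $\sF$-trace on $\cC$. By Theorem \ref{zhu}(b) and Lemma \ref{top}, we get an isomorphism of $\sF$-traces with $Z(\varphi)$-action
\begin{equation}\label{key}
t_x\cong\bigoplus_{\tau\in\Irr_\bc}m_\tau\otimes\cF_\tau|_\varphi .
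\end{equation}

By Lemma \ref{traces}, every simple trace occurs in some $t_x$, hence in some $m_\tau$. Let $X$ be the sum of the simple objects of $\cC$. Theorem \ref{lus}(b) gives
\[\sum_{\tau\in\Irr_\bc}\dim m_\tau(X)=\sum_{t\text{ simple}}\dim t(X).\]
So each simple trace occurs exactly once in $\bigoplus_\tau m_\tau$. No $m_\tau$ is zero, and there are as many $\tau$ as simple traces. Therefore each $m_\tau$ is simple, and $\tau\mapsto m_\tau$ is a bijection onto the simple traces.

Define $(\vb,\psi)$ by $m_\tau\cong t_{\vb,\psi}$. By \eqref{key}, the fiber $\cF_\tau|_\varphi$ is the multiplicity space of $t_{\vb,\psi}$ in $t_x$. Now (ii) follows from Lemmas \ref{traces} and \ref{top}.
\end{proof}

\begin{defi}
The \emph{Macdonald--Vogan correspondence} is the map
\[\cM:\Irr\Gb\to\overline\Phi,\qquad \tau\mapsto\vb,\]
given by Theorem \ref{leading}.
\end{defi}

The map $\cM$ is surjective, since every finite parameter lies over $C_\bc$ for some $\sF$-stable cell. By (i) and (ii), the parameter $\cM(\tau)$ is determined by the support of $\cF_\tau$ alone.

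\section{Parametrization of the fibers of $\cM$}\label{s5}

Theorem \ref{leading} parametrizes a fiber of $\cM$ by projective representations of $A_{\vb}$. We now remove the cocycle.

\begin{prop}\label{untwist}
For every $\vb\in\overline\Phi$ there is a graded isomorphism $\mathfrak E_{\vb}\cong\Lambda[A_{\vb}]$.
\end{prop}
\begin{proof}
Theorem \ref{leading} gives $|\Irr\Gb|=\sum_{\vb}|\Irr\mathfrak E_{\vb}|$. We always have $|\Irr\mathfrak E_{\vb}|\le|\Irr A_{\vb}|$, so \eqref{count} forces equality for every $\vb$. If $\mathbb G$ is semisimple and simply connected, Lemma \ref{bog} finishes the proof.

In general, let $\mathbb G_{\mathrm{sc}}$ be the simply connected cover of the derived group. Its dual is the adjoint quotient of $\Gd$. Let $\vb'=(g',\bar x')$ be the image of $\vb$ in this quotient. The set $\mathcal P$ and the derived algebra of $\fh$ are the same for the two groups. So are $\overline R$ and $Y$, and the functors $T_z$, $T_x$ agree with those attached to the images of $z$ and $x$. By Proposition \ref{kernel}, the map $\Ab_g\to\Ab_{g'}$ is injective.

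By \eqref{placed}, a bimodule $S_X$ for $\mathbb G_{\mathrm{sc}}$, with its equivariance restricted to $Z_g$, is a direct sum of bimodules $S_{X'}$ for $\mathbb G$. A morphism $T_aT_x\to T_xT_a$ of semilinear functors for $\mathbb G$ is therefore also one for $\mathbb G_{\mathrm{sc}}$. Both spaces of morphisms are lines, so they coincide. Thus $\mathfrak E_{\vb}$ is the part of $\mathfrak E_{\vb'}$ supported on the subgroup $A_{\vb}\subset A_{\vb'}$, and its cocycle is trivial.
\end{proof}

\begin{theorem}\label{fibers}
For each $\vb\in\overline\Phi$ there is a bijection
\[\Irr A_{\vb}\to\cM^{-1}(\vb),\qquad\psi\mapsto\tau(\vb,\psi),\]
canonical up to twisting by a character of $A_{\vb}$, with the following property. For each lift $\varphi$ of $\vb$ there is a character $\varepsilon_\varphi$ of $\pi_0(Z(\varphi))$ such that
\[\cF_{\tau(\vb,\psi)}|_\varphi\cong\varepsilon_\varphi\otimes(\psi\circ\iota)\qquad\text{for all }\psi\in\Irr A_{\vb}.\]
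\end{theorem}
\begin{proof}
Choose an isomorphism as in Proposition \ref{untwist}. Two choices differ by a character of $A_{\vb}$. By \eqref{jmap}, we have $j_\varphi(z)=\varepsilon_\varphi(z)\iota(z)$ for a character $\varepsilon_\varphi$ of $Z(\varphi)$. Theorem \ref{leading} gives the bijection and the formula.

It remains to show that $\varepsilon_\varphi$ is trivial on $Z(\varphi)^\circ$. This group lies in $N_g$. For $z\in Z(\varphi)^\circ$, choose an isomorphism $T_z\cong\mathrm{id}$ in $\cD$. It is given by a unit $v\in\overline R$ that implements the automorphism $z$. Conjugation by $T_x$ replaces $v$ by $x(v)$. On the other hand, it multiplies the isomorphism by $\varepsilon_\varphi(z)^{\pm1}$, by the definition of $j_\varphi$. Multiplication by $v$ and by $x(v)$ have the same determinant on $\overline R$. Hence $\varepsilon_\varphi(z)^{\dim\overline R}=1$. The character $\varepsilon_\varphi$ is algebraic, by the formula with $\psi=1$, so it is trivial on the connected group $Z(\varphi)^\circ$.
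\end{proof}

\section{Compatibility with the local Langlands parametrization}\label{s6}

Let $\varphi$ be a tame parameter, and let $\rho$ be an irreducible algebraic representation of $Z(\varphi)$. Let $i_\varphi:BZ(\varphi)\to\cX$ be the natural map, and let $\mathbb L^R$ be the right adjoint of $\mathbb L$. The smooth representation of $G$ that the categorical correspondence attaches to $(\varphi,\rho)$ is
\[\pi(\varphi,\rho)=H^0\big(\mathbb L^R(i_{\varphi*}\rho)\big).\]
Its parahoric restriction is the representation of $\Gb$ on the vectors fixed by the pro-unipotent radical $K^+$ of $K$.

\begin{theorem}\label{compat}
Let $\varphi=(g,x)$ be a tame parameter. Let $\tau=\tau(\vb,\psi)\in\Irr\Gb$, and let $C$ be the special class underlying $\vb$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $\tau$ occurs in $\pi(\varphi,\rho)^{K^+}$, then $g\in\overline C$.
\item Suppose that $g\in C$. Then $\tau$ occurs in $\pi(\varphi,\rho)^{K^+}$ for some $\rho$ if and only if $\varphi$ lifts $\vb$. In that case
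\[\Hom_{\Gb}\big(\tau,\pi(\varphi,\rho)^{K^+}\big)\cong\Hom_{Z(\varphi)}\big(\varepsilon_\varphi\otimes(\psi\circ\iota),\rho\big)\]
for every $\rho$. In particular, only representations $\rho$ of $\pi_0(Z(\varphi))$ contribute.
\end{enumerate}
\end{theorem}
\begin{proof}
The representation $\cind_K^G\tau$ is projective, and $\cF_\tau$ is a sheaf in degree $0$. Frobenius reciprocity and the two adjunctions give
\[\Hom_{\Gb}\big(\tau,\pi(\varphi,\rho)^{K^+}\big)\cong\Hom_\cX(\cF_\tau,i_{\varphi*}\rho)\cong\Hom_{Z(\varphi)}(\cF_\tau|_\varphi,\rho).\]
Now apply Theorems \ref{leading} and \ref{fibers}.
\end{proof}

For $\varphi$ lifting $\vb$, define the \emph{head} of the parahoric restriction of $\pi(\varphi,\rho)$ as the sum of its constituents in $\cM^{-1}(\vb)$. Theorem \ref{compat} says that the head corresponds to the representation of $A_{\vb}$ induced along $\iota$ from $\rho\otimes\varepsilon_\varphi^{-1}$. All the other constituents are attached to strictly larger classes. The multiplicity one statement of \cite{Co} extends as follows.

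\begin{cor}\label{multone}
Let $\varphi$ lift $\vb$. Assume that $A_{\vb}$ is abelian or that $\iota$ is surjective. Then $\tau(\vb,\psi)$ occurs in $\pi(\varphi,\rho)^{K^+}$ for exactly one $\rho$, namely $\rho=\varepsilon_\varphi\otimes(\psi\circ\iota)$, and it occurs with multiplicity one.
\end{cor}
\begin{proof}
Under either assumption $\psi\circ\iota$ is irreducible.
\end{proof}

\begin{rmk}
Let $\mathbb G=Sp_4$, so that $\Gd=SO_5$, and let $g$ be unipotent. The class of Jordan type $(2,2,1)$ is not special, so it is the leading class of no $\cF_\tau$.

For type $(3,1,1)$, the reductive part of $Z_g$ is $O_2$ and $\Ab_g=\mathbb Z/2\mathbb Z$. There are two finite parameters, each with a fiber of two elements. These are the four members of the non-trivial family of unipotent representations. Write $x=x_0y$, where $x_0$ is given by the cocharacter of an $\mathfrak{sl}_2$-triple and $y\in O_2$.
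\begin{enumerate}
\item If $y\in SO_2$ is generic, then $Z(\varphi)=SO_2$ and $\iota$ is trivial. Both members of the fiber occur in $\pi(\varphi,1)$.
\item If $y$ is a reflection, then $Z(\varphi)=(\mathbb Z/2\mathbb Z)^2$ and $\iota$ is surjective. The two members of the fiber occur in two different representations $\pi(\varphi,\rho)$. The two remaining values of $\rho$ have zero head.
\end{enumerate}
\end{rmk}

\begin{thebibliography}{99}
\bibitem{Be} R. Bezrukavnikov, On two geometric realizations of an affine Hecke algebra, Publ. Math. IH\'ES 123 (2016).
\bibitem{BFO} R. Bezrukavnikov, M. Finkelberg, V. Ostrik, On tensor categories attached to cells in affine Weyl groups III, Israel J. Math. 170 (2009).
\bibitem{BL} R. Bezrukavnikov, I. Losev, On dimension growth of modular irreducible representations of semisimple Lie algebras, Progr. Math. 326 (2018).
\bibitem{BM} R. Bezrukavnikov, I. Mirkovi\'c, Representations of semisimple Lie algebras in prime characteristic and the noncommutative Springer resolution, Ann. of Math. 178 (2013).
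\bibitem{BMR} R. Bezrukavnikov, I. Mirkovi\'c, D. Rumynin, Localization of modules for a semisimple Lie algebra in prime characteristic, Ann. of Math. 167 (2008).
\bibitem{BR} R. Bezrukavnikov, S. Riche, Affine braid group actions on derived categories of Springer resolutions, Ann. Sci. \'ENS 45 (2012).
\bibitem{Bo} F. Bogomolov, The Brauer group of quotient spaces by linear group actions, Math. USSR Izv. 30 (1988).
\bibitem{BoM} W. Borho, R. MacPherson, Partial resolutions of nilpotent varieties, Ast\'erisque 101--102 (1983).
\bibitem{Co} E. Collacciani, A reduction over finite fields of the tame local Langlands correspondence for $SL_N$, arXiv:2501.09085.
\bibitem{EGNO} P. Etingof, S. Gelaki, D. Nikshych, V. Ostrik, Tensor categories, AMS, 2015.
\bibitem{Im} N. Imai, Finite Langlands correspondence, arXiv:2508.15101.
\bibitem{IV} N. Imai, D. Vogan, Langlands parameters for reductive groups over finite fields, arXiv:2506.06961.
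\bibitem{LO} I. Losev, V. Ostrik, Classification of finite-dimensional irreducible modules over $W$-algebras, Compos. Math. 150 (2014).
\bibitem{Lu84} G. Lusztig, Characters of reductive groups over a finite field, Ann. of Math. Studies 107, 1984.
\bibitem{Lu88} G. Lusztig, On the representations of reductive groups with disconnected centre, Ast\'erisque 168 (1988).
\bibitem{Lu89} G. Lusztig, Cells in affine Weyl groups IV, J. Fac. Sci. Univ. Tokyo 36 (1989).
\bibitem{Lu14} G. Lusztig, Families and Springer's correspondence, Pacific J. Math. 267 (2014).
\bibitem{Lu15} G. Lusztig, Unipotent representations as a categorical centre, Represent. Theory 19 (2015).
\bibitem{Lu17} G. Lusztig, Non-unipotent representations and categorical centres, Bull. Inst. Math. Acad. Sin. 12 (2017).
\bibitem{LY} G. Lusztig, Z. Yun, Endoscopy for Hecke categories, character sheaves and representations, Forum Math. Pi 8 (2020).
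\bibitem{Ma} I. G. Macdonald, Zeta functions attached to finite general linear groups, Math. Ann. 249 (1980).
\bibitem{Os} V. Ostrik, Tensor categories attached to exceptional cells in Weyl groups, IMRN (2014).
\bibitem{Pr} O. Propp, Ph.D. thesis, MIT, 2023.
\bibitem{Re} M. Reeder, Formal degrees and $L$-packets of unipotent discrete series representations of exceptional $p$-adic groups, J. Reine Angew. Math. 520 (2000).
\bibitem{Rv} W. Reeves, Unipotent representations and the categorical trace of Frobenius, arXiv:2609.39721.
\bibitem{SZ} A. Silberger, E.-W. Zink, Explicit Shintani base change and the Macdonald correspondence for characters of $GL_n(k)$, J. Algebra 319 (2008).
\bibitem{Vo} D. Vogan, lecture at the workshop New Developments in Representation Theory, Singapore, 2016.
\bibitem{Zh} X. Zhu, Tame categorical local Langlands correspondence, arXiv:2504.07482.
\end{thebibliography}

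\end{document}
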